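\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\def\Z{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\Ab{{\mathbb A}}
\def\OO{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\mm{{\mathfrak m}}
\def\nn{{\mathfrak n}}
\def\Hom{{\rm Hom}}
\def\Ker{{\rm Ker}}
\def\Gal{{\rm Gal}}
\def\Aut{{\rm Aut}}
\def\gr{{\rm gr}}

\title{Unramified solvable extensions of quadratic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that every finite solvable group is the Galois group of an everywhere unramified geometric extension of infinitely many quadratic extensions of any given global function field.
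\end{abstract}

\maketitle

\section{Introduction}

Unramified abelian extensions of a quadratic number field are governed by its class group, and the Cohen--Lenstra heuristics suggest that all finite abelian groups occur as their Galois groups. A folklore conjecture goes further: every finite group $G$ should be the Galois group of an everywhere unramified extension of a quadratic field, see, e.g., K\"onig, Neftin, Sonn~\cite[Quest.\,1]{KNS}. The same problem arises for quadratic extensions of a global function field $K$. Here one asks for geometric extensions, that is, the constant field is not allowed to grow. Thus for $K=\FF_q(t)$, one looks for a hyperelliptic curve over $\FF_q$ with a geometrically connected \'etale $G$-cover defined over $\FF_q$.

Such covers have been counted with the help of Hurwitz spaces by Ellenberg, Venkatesh, Westerland~\cite{EVW}, by Wood~\cite{Wood}, by Liu, Wood, Zureick-Brown~\cite{LWZ}, and by Landesman and Levy~\cite[\S\,1.3]{LL}. In all these works, $q$ has to be large in terms of $G$. When the constant field is ample instead of finite, the problem is solved in~\cite[\S\,3]{KNS}. For a fixed constant field, there are results on abelian groups. \v{C}esnavi\v{c}ius~\cite[\S\,5]{Ces} showed that class groups of quadratic extensions of $K$ have unbounded $\ell^m$-rank if $\ell$ is not the characteristic and $K$ contains a certain finite field depending on $\ell^m$. Setayesh and Tsimerman~\cite{ST} obtained unbounded $\ell$-rank already over a prime field.

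We solve the problem for all solvable groups and all global function fields. No restriction is imposed on $q$, and the order of $G$ may be divisible by the characteristic. Moreover, quadratic extensions can be replaced by extensions of any given degree $d\geqslant 2$, and finitely many given places of $K$ can be required to split completely, see Corollary~\ref{cor:main}. In particular, every finite abelian group embeds into the class group of a degree $d$ extension of $K$, see Corollary~\ref{cor:class}. We also prove an equivariant statement, which realizes over a fixed finite field the solvable admissible $\Gamma$-groups of~\cite{LWZ}, see Theorem~\ref{theo:main} and Remark~\ref{rmk:adm}. Our method gives no densities and does not settle the case of non-solvable groups.

The covers are built step by step, and at each step we pull back along a tower of maps $\PP^1\to\PP^1$. In the limit, unramified abelian covers are controlled by the kernel of $F-1$ on the first geometric cohomology group, where $F$ is the Frobenius, while obstructions to embedding problems are controlled by the cokernel. At any finite level, the kernel and the cokernel have the same order. The main point is that in suitable towers the kernel becomes infinite and the cokernel becomes finite. We use the tower of Latt\`es maps of a supersingular elliptic curve, see Proposition~\ref{prop:lattes}, and a tower of additive polynomials, see Proposition~\ref{prop:additive}. Finitely many obstructions are then removed by a simple form of Shafarevich's shrinking process~\cite{Sha},~\cite{SW}, see Proposition~\ref{prop:shrink}. The idea of treating cohomology in a geometric $\ell$-adic tower as an Iwasawa module with a semilinear action of Frobenius appears in the work of Ellenberg~\cite{Ell} on Selmer groups.

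\section{Embedding problems with few obstructions}\label{sec:abstr}

Let $\Pi$ be a profinite group, let $\rho\colon\Pi\to H$ be a surjection onto a finite group, and let $\ell$ be a prime. All homomorphisms from $\Pi$ are continuous. Finite $\FF_\ell[H]$-modules are regarded as $\Pi$-modules via $\rho$.

Let $Q$ be a finite $\ell$-group with an action of $H$. By a simple quotient of $Q$, we mean a simple $\FF_\ell[H]$-module that admits an $H$-equivariant surjection from $Q$.

\begin{prop}\label{prop:shrink}
Assume that
\begin{itemize}
\item[(i)]
the group $H^2(\Pi,A)$ is finite for every simple $\FF_\ell[H]$-module $A$;
\item[(ii)]
the group $H^1(\Pi,A)$ is infinite for every simple quotient $A$ of $Q$.
\end{itemize}
Then $\rho$ lifts to a surjective homomorphism $\Pi\to Q\rtimes H$.
\end{prop}
\begin{proof}
Put $N=\Ker(\rho)$. Let $P_m$ be the free product of $m$ copies of $Q$, with $H$ acting on each copy. Put
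$$
P_m^1=P_m\,,\qquad P_m^{c+1}=(P_m^c)^{\ell}\,[P_m^c,P_m]\,,\qquad G_{m,c}=(P_m/P_m^{c+1})\rtimes H\,.
$$
The groups $P_m/P_m^{c+1}$ are finite $\ell$-groups, and $G_{1,c}=Q\rtimes H$ for large $c$. We show by induction on $c$ that $\rho$ lifts to a surjection $\Pi\to G_{m,c}$ for all $m$.

Let $c=1$ and let $W=P_m/P_m^2$. The maximal semisimple quotient of $W$ has the form $A_1\oplus\ldots\oplus A_s$, where the $A_i$ are simple quotients of $Q$. A lift of $\rho$ is given by a cocycle with values in $W$. Its restriction to $N$ is a $\Pi$-equivariant homomorphism, so the lift is surjective as soon as $N$ maps onto $\bigoplus_i A_i$. By condition~(i), the second cohomology of any finite $\FF_\ell[H]$-module is finite. Hence the image $V$ of the map
$$
H^1(\Pi,W)\longrightarrow \mbox{$\bigoplus\limits_i$}\, H^1(\Pi,A_i)
$$
has finite index, and each group $V_i=V\cap H^1(\Pi,A_i)$ is infinite by condition~(ii). The restriction map $V_i\to\Hom_\Pi(N,A_i)$ has finite kernel, and only finitely many homomorphisms $N\to A_i$ vanish on a given open subgroup. Thus we can choose successively $v_i\in V_i$ such that $v_i|_N$ does not vanish on the common kernel of $v_1|_N,\ldots,v_{i-1}|_N$. Since $A_i$ is simple, this kernel maps onto $A_i$. Therefore any preimage of $v_1+\ldots+v_s$ in $H^1(\Pi,W)$ gives a surjective lift.

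Now let $c\geqslant 2$. The group $G_{m,c}$ is an extension of $G_{m,c-1}$ by the $\FF_\ell[H]$-module ${L_m=P_m^c/P_m^{c+1}}$. Fix $m$, put $r=\dim H^2(\Pi,L_m)$, and take $n>rc(\ell-1)$. By induction, there is a surjective lift $\psi\colon\Pi\to G_{mn,c-1}$. Let $\omega\in H^2(\Pi,L_{mn})$ be the obstruction to lifting $\psi$ to $G_{mn,c}$.

Regard $P_{mn}$ as the free product of $n$ copies of $P_m$. For $a\in\{0,1\}^n$, let $f_a\colon P_{mn}\to P_m$ be the identity on the $j$-th copy if $a_j=1$ and be trivial on it if $a_j=0$. The map $f_a$ is $H$-equivariant and is surjective when $a\ne 0$. The obstruction to lifting $f_a\circ\psi$ to $G_{m,c}$ equals $(f_a)_*\,\omega$.

Call the elements of the $n$ copies of $P_m$ words of weight one. Words of weight $i+1$ are the expressions $w^\ell$ and $[w,y]$, where $w$ has weight $i$ and $y$ has weight one. By induction, the words of weight $c$ span $L_{mn}$. Such a word involves at least one and at most $c$ copies of $P_m$, and it becomes trivial when any of these copies is killed. Choosing a basis of $L_{mn}$ among these words, we find linear maps $\theta_I\colon L_{mn}\to L_m$ such that on $L_{mn}$ we have
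$$
f_a=\sum_{1\leqslant |I|\leqslant c}\Big(\prod_{j\in I}a_j\Big)\,\theta_I\,,\qquad I\subset\{1,\ldots,n\}\,.
$$
Taking for $a$ the characteristic function of $I$, we see by induction on $|I|$ that each $\theta_I$ is $H$-equivariant. Hence $(f_a)_*\,\omega$ is a polynomial in $a$ of degree at most $c$, without constant term, with coefficients $(\theta_I)_*\,\omega$. After the substitution $a_j=x_j^{\ell-1}$, its vanishing amounts to $r$ equations of degree at most $c(\ell-1)$ in $n$ variables over $\FF_\ell$. By the Chevalley--Warning theorem, there is $a\ne 0$ with $(f_a)_*\,\omega=0$.

Thus the surjection $f_a\circ\psi$ lifts to $G_{m,c}$. The lift is surjective, because $L_m$ lies in the Frattini subgroup of $P_m/P_m^{c+1}$.
\end{proof}

\begin{cor}\label{cor:shrink}
Under the assumptions of Proposition~\ref{prop:shrink}, the surjective lift can be chosen to be trivial on any given elements $\sigma_1,\ldots,\sigma_d\in\Ker(\rho)$.
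\end{cor}
\begin{proof}
Let $J\subset\Pi$ be the closed normal subgroup generated by the $\sigma_i$. There is an exact sequence
$$
0\to H^1(\Pi/J,A)\to H^1(\Pi,A)\to\Hom_\Pi(J,A)\to H^2(\Pi/J,A)\to H^2(\Pi,A)\,,
$$
and the group $\Hom_\Pi(J,A)$ is finite. So Proposition~\ref{prop:shrink} applies to $\Pi/J$.
\end{proof}

\section{Towers of projective lines}\label{sec:towers}

Let $k=\FF_q$ be a finite field of characteristic $p$ and let $F\in\Gal(\bar k/k)$ be the Frobenius. Given a Galois module $V$, denote by $V^F$ and $V_F$ the kernel and the cokernel of $F-1$ on $V$. They have the same order when $V$ is finite. A bar over a scheme denotes the extension of scalars to $\bar k$. Sheaves and their cohomology are \'etale.

Curves are smooth and projective unless stated otherwise, and a cover is a finite separable morphism of curves. Put $X=\PP^1_k$. We say that a closed point splits in a cover if its fiber is a disjoint union of copies of this point. Note that a connected cover of $X$ in which $\infty$ splits is geometrically connected.

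Given covers $Y\to X$ and $h\colon X'\to X$, denote by $Y_h$ the normalization of $Y\times_X X'$, viewed as a cover of $X'$. If $x\in X$ splits in $Y$, then all points of $h^{-1}(x)$ split in $Y_h$. If the two covers have no common branch point, then $Y_h=Y\times_X X'$.

\begin{lemma}\label{lem:disjoint}
Let $Y\to X$ and $h\colon X'\to X$ be geometrically connected covers that have either coprime degrees or no common branch point. Then $Y_h$ is geometrically connected. The same holds for covers of $\overline X$.
\end{lemma}
\begin{proof}
In both cases, the corresponding extensions of $\bar k(X)$ are linearly disjoint. In the second case, this is because the intersection of their Galois closures is unramified over the simply connected curve $\overline X$.
\end{proof}

\begin{lemma}\label{lem:poles}
Let $X'$ be a geometrically connected curve and let $S\subset X'$ be a finite set of closed points. For any large prime $\lambda$, there is a cover $X'\to X$ of degree $\lambda$ that sends $S$ to $\infty$.
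\end{lemma}
\begin{proof}
By F.\,K.\,Schmidt's theorem, we can enlarge $S$ so that the degrees of its points have greatest common divisor one. Then any large $\lambda$ is the degree of a divisor $D=\sum_{x\in S}n_x\cdot x$ with all $n_x\geqslant 1$, and $H^1\big(X',\OO(D-\sum_{x\in S}x)\big)=0$. Hence there is a function whose divisor of poles is exactly $D$. It defines a separable morphism when $\lambda\ne p$.
\end{proof}

Until the end of Section~\ref{sec:p}, we fix the following data:
\begin{itemize}
\item
a connected cover $g\colon Y\to X$ in which $\infty$ splits, and a subgroup $H\subset\Aut(Y/X)$;
\item
a normal subgroup $H_0\subset H$ that acts freely on $\overline Y$;
\item
a prime $\ell$ that does not divide the order of $\Gamma=H/H_0$;
\item
a finite $\ell$-group $Q$ with an action of $H$.
\end{itemize}
Put $C=Y/H_0$, $B=Y/H$, and let $d$ be the degree of $B$ over $X$. For the application to quadratic extensions, it is enough to consider $H=H_0$ and $d=2$.

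We say that $Q$ is realizable over $Y$ if there are a cover $h\colon X\to X$ with $h(\infty)=\infty$ and a connected Galois cover $Z\to B_h$ with group $Q\rtimes H$ such that $Z/Q=Y_h$ as $H$-covers of $B_h$, the morphism $Z\to Y_h$ is \'etale, and $\infty$ splits in $Z$. We will show that this is always the case under the following assumption:
\begin{equation}\label{eq:star}
d\geqslant 2\,,\quad\mbox{or $H$ acts non-trivially on every simple quotient of $Q$}\,.
\end{equation}
If $h\colon X\to X$ is a cover such that $h(\infty)=\infty$ and $Y_h$ is connected, then we may replace $Y$ by $Y_h$ in this problem.

Given a simple $\FF_\ell[H]$-module $A$, define a constructible sheaf on $X$ by the formula
$$
\cA=(g_*A)^H\,.
$$
Let $\cA_C$ be the locally constant sheaf on $C$ associated with $A$ and the \'etale cover $Y\to C$. Then $\cA$ is the direct summand of $\Gamma$-invariants in the direct image of $\cA_C$. It follows that
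\begin{equation}\label{eq:H02}
H^0(\overline X,\cA)=A^H\,,\qquad H^2(\overline X,\cA)=A_H(-1)\ \mbox{ if }\ \ell\ne p\,.
\end{equation}
The second cohomology of any $p$-torsion sheaf on $\overline X$ vanishes, see~\cite[Exp.\,X, Cor.\,5.2]{SGA4}. At a rational point that splits in $Y$, the stalk of $\cA$ has dimension $d\cdot\dim A$ and $F$ acts on it trivially.

By a tower, we mean a sequence of covers
$$
X=X_0\longleftarrow X_1\longleftarrow X_2\longleftarrow\ldots\,,\qquad X_n=\PP^1_k\,,
$$
sending $\infty$ to $\infty$, such that the compositions $h_n\colon X_n\to X$ have no common branch point with $g$. Given a tower, put
$$
\cC=\varinjlim\, (h_n)_*\FF_\ell\,,\qquad D(A)=\varinjlim H^1(\overline X_n,h_n^*\cA)=H^1(\overline X,\cA\otimes\cC)\,.
$$

\begin{prop}\label{prop:criterion}
Assume that there is a tower such that
\begin{itemize}
\item[(i)]
the group $D(A)_F$ is finite for every simple $\FF_\ell[H]$-module $A$;
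\item[(ii)]
the group $D(A)^F$ is infinite for every simple quotient $A$ of $Q$.
\end{itemize}
Then $Q$ is realizable over $Y$.
\end{prop}
\begin{proof}
Let $Y_n$, $C_n$, $B_n$ be the pull-backs of $Y$, $C$, $B$ along $h_n$. They are geometrically connected by Lemma~\ref{lem:disjoint}. Let $\Omega_n$ be the maximal unramified extension of $k(C_n)$ in a fixed separable closure, and put
$$
\Pi_n=\Gal\big(\Omega_n/k(B_n)\big)\,,\qquad \Pi=\varprojlim\Pi_n=\Gal\big(\mbox{$\bigcup_n\Omega_n\,/\,\bigcup_n k(B_n)$}\big)\,.
$$
The covers $Y_n$ define a surjection $\rho\colon\Pi\to H$. The group $\Pi_n$ is an extension of $\Gamma$ by $\pi_1(C_n)$, so we have natural maps
$$
H^i(\Pi_n,A)=H^i\big(\pi_1(C_n),A\big)^\Gamma\longrightarrow H^i(C_n,\cA_C)^\Gamma=H^i(X_n,h_n^*\cA)\,,
$$
which are bijective for $i=1$ and injective for $i=2$. We also have exact sequences
$$
0\longrightarrow H^{i-1}(\overline X_n,h_n^*\cA)_F\longrightarrow H^i(X_n,h_n^*\cA)\longrightarrow H^i(\overline X_n,h_n^*\cA)^F\longrightarrow 0\,,
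$$
and the dimension of $H^2(\overline X_n,h_n^*\cA)$ is at most $\dim A$. In the limit, we find that $\Pi$ satisfies the assumptions of Proposition~\ref{prop:shrink}.

The points of the curves $B_n$ over $\infty\in X_n$ are rational and form $d$ compatible sequences, that is, $d$ places of the field $\bigcup_n k(B_n)$. Extend each of them to $\bigcup_n\Omega_n$ and let ${\sigma_1,\ldots,\sigma_d\in\Pi}$ be the Frobenius elements. They are well-defined and lie in $\Ker(\rho)$, because $\infty$ splits in $Y_n$. Corollary~\ref{cor:shrink} gives a surjective lift $\Pi\to Q\rtimes H$ that kills all $\sigma_i$. For large $n$, the corresponding field extension descends to a Galois extension of $k(B_n)$ inside $\Omega_n$ with the same group. This is the function field of the required curve $Z$.
\end{proof}

\begin{remark}\label{rmk:inj}
By Lemma~\ref{lem:disjoint}, a connected \'etale cover of $\overline C$ remains connected over $\overline C_n$. Thus the homomorphisms $\pi_1(\overline C_n)\to\pi_1(\overline C)$ are surjective and the map $H^1(\overline X,\cA)\to D(A)$ is injective.
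\end{remark}

\section{The case of a prime different from the characteristic}\label{sec:l}

In this section $\ell\ne p$. There is an elliptic curve over $\FF_p$ whose Frobenius has square $-p$, see~\cite[Theor.\,4.1]{Wat}. Let $E$ be its extension of scalars to $k$ and let $T\simeq\Z_\ell^2$ be the Tate module of $E$. Then $\gamma=F^{4(\ell-1)}$ acts on $T$ as multiplication by the integer $c=q^{2(\ell-1)}$, which is congruent to $1$ modulo $\ell$. Put
$$
R=\FF_\ell[[T]]=\FF_\ell[[u,v]]\,,
$$
where $1+u$, $1+v$ correspond to a basis of $T$. Let $R^+\subset R$ be the ring of invariants of the automorphism $-1$ of $T$.

Recall that the invariants of any finite group of automorphisms of $T$ form a complete Noetherian local domain of dimension two, over which $R$ is finite. Indeed, $R$ is finite already over the closed subring generated by the elementary symmetric functions of the orbits of $u$ and $v$.

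\begin{lemma}\label{lem:fixed}
An element of the fraction field of $R$ that is fixed by $\gamma$ belongs to $\FF_\ell$.
\end{lemma}
\begin{proof}
The action of $\gamma$ on $\FF_\ell((u))$ sends $1+u$ to $(1+u)^c$ and has infinite order. The field $\FF_\ell((u))$ is finite over the closed subfield generated by any non-constant element. Hence a positive power of $\gamma$ fixes only constants in $\FF_\ell((u))$, and likewise in $\FF_\ell((v))$.

Now let $f=\sum_j f_jv^j\in\FF_\ell((u))((v))$ be fixed by $\gamma$. Suppose that not all $f_j$ are constant, and take the least $j$ with $f_j\notin\FF_\ell$. Since $\gamma(v)\in v+v^2\FF_\ell[[v]]$, comparing the coefficients of $v^j$ gives $\gamma(f_j)-f_j\in\FF_\ell$. Then $\gamma^\ell$ fixes $f_j$, which is impossible. So $f\in\FF_\ell((v))$, and thus $f\in\FF_\ell$.
\end{proof}

\begin{lemma}\label{lem:module}
Let $M$ be a finitely generated torsion-free $R^+$-module with a continuous semilinear action of $\Gal(\bar k/k)$. Then $M^F$ is finite, and $M_F$ is either zero or infinite.
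\end{lemma}
\begin{proof}
Consider a minimal linear relation over the fraction field of $R^+$ between elements of $M^F$, normalized so that one coefficient is $1$. Its coefficients are fixed by $\gamma$, so they lie in $\FF_\ell$ by Lemma~\ref{lem:fixed}. Hence the dimension of $M^F$ is at most the rank of $M$.

Write $\Gal(\bar k/k)=\Z_\ell\times\Delta$. Averaging over $\Delta$ shows that $N=M^\Delta$ is a Galois equivariant direct summand of $M$ and that $N_F=M_F$. Suppose that $M_F\ne 0$. The group $\Delta$ acts on $T$ through a finite quotient. Thus $N$ is a non-zero finitely generated torsion-free module over the two-dimensional local domain $(R^+)^\Delta$. Let $\nn$ be the maximal ideal of this ring. By the Hilbert--Samuel theorem, the dimensions of the spaces $N_j=\nn^jN/\nn^{j+1}N$ are unbounded.

Choose $e$ such that $F^{\ell^e}$ acts trivially on $N/\nn N$ and on $\nn/\nn^2$. Then $(F-1)^{\ell^e}=F^{\ell^e}-1$ vanishes on all $N_j$. Therefore
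$$
\dim N_F\geqslant\dim\,(N/\nn^{j+1}N)_F=\dim\,(N/\nn^{j+1}N)^F\geqslant\dim N_j^F\geqslant \ell^{-e}\dim N_j
$$
for all $j$, and $N_F$ is infinite.
\end{proof}

Identify $E/\{\pm1\}$ with $X$ so that the origin goes to $\infty$, and let $\Sigma\subset X$ be the branch locus of the double cover $E\to X$. Multiplication by $\ell^n$ on $E$ descends to the Latt\`es map $h_n\colon X\to X$. This map fixes $\infty$ and is \'etale over $X\smallsetminus\Sigma$. If $g$ is \'etale over $\Sigma$, then the maps $h_n$ form a tower, which we call the Latt\`es tower.

\begin{prop}\label{prop:lattes}
Assume that $g$ is \'etale over $\Sigma$, and let $A$ be a simple $\FF_\ell[H]$-module. Then for the Latt\`es tower, the group $D(A)_F$ is finite, and the group $D(A)^F$ is either zero or infinite.
\end{prop}
\begin{proof}
We start by describing the sheaf $\cC$. Let $\xi$ be a point of $E$ over the separable closure of $k(X)$ that lies above the generic point of $X$. An element $\sigma$ of the absolute Galois group of $k(X)$ sends $\xi$ to $\varepsilon(\sigma)\xi$ with $\varepsilon(\sigma)=\pm1$. The geometric generic fiber of $h_n$ is the set of points $y$ of $E$ with $\ell^ny=\xi$, and $\sigma$ acts on it by $y\mapsto\varepsilon(\sigma)\sigma(y)$. A compatible choice of base points identifies the inverse limit of these fibers with $T$, and the action takes the form
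$$
\tau\longmapsto\varepsilon(\sigma)\sigma(\tau)+b(\sigma)\,,\qquad \tau,\,b(\sigma)\in T\,.
$$
The absolute Galois group of $\bar k(E)$ acts through the full group of translations, because multiplication by $\ell^n$ is a connected Galois cover of $\overline E$.

The generic stalk of $\cC$ is the space of locally constant functions $T\to\FF_\ell$. Translations make it into an $R$-module, which is Pontryagin dual to $R$. By the above formula, the action of $R^+$ commutes with the absolute Galois group of $\bar k(X)$. Since $\cC$ is the direct image of its restriction to $X\smallsetminus\Sigma$, the ring $R^+$ acts on the sheaf $\cC$ over $\overline X$. Thus the Pontryagin dual $M$ of $D(A)$ is a compact $R^+$-module with a continuous semilinear action of $\Gal(\bar k/k)$. The groups $D(A)_F$ and $D(A)^F$ are dual to $M^F$ and $M_F$, respectively. By Lemma~\ref{lem:module}, it suffices to show that $M$ is finitely generated and torsion-free.

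Let $U\subset\overline X$ be the complement to $\Sigma$ and to the branch locus of $g$. This is an affine curve. Put $D_c=H^1_c(U,\cA\otimes\cC)$. The natural $R^+$-linear map $D_c\to D(A)$ is surjective, so $M$ is a submodule of the dual $M_c$ of $D_c$. We prove both properties for $M_c$.

The group $H^0_c(U,-)$ vanishes on direct limits of locally constant sheaves, so the functor $H^1_c(U,-)$ is left exact on them. Let $\mm\subset R^+$ be the maximal ideal, and let square brackets denote the annihilated subobject. Since $\mm$ is finitely generated, we get
$$
D_c[\mm]=H^1_c\big(U,\cA\otimes\cC[\mm]\big)\,.
$$
The stalk of $\cC[\mm]$ is dual to the finite ring $R/\mm R$. Hence $M_c/\mm M_c$ is finite, and $M_c$ is finitely generated by Nakayama's lemma for compact modules.

Let $z\in\mm$ be non-zero. Since $R$ is a domain, multiplication by $z$ is surjective on $\cC|_U$. Hence $D_c/zD_c$ embeds into $H^2_c\big(U,\cA\otimes\cC[z]\big)$. Up to a Tate twist, the latter group is dual to the space of $\pi_1(U)$-invariants in $V^\vee\otimes R/zR$, where $V$ is the generic stalk of $\cA$. Some open subgroup of $\pi_1(U)$ acts trivially on $V$ and acts on $R$ through an open subgroup of translations. So the invariants are killed by $u^{\ell^m}$ and $v^{\ell^m}$ for some $m$. These two elements are coprime in the factorial ring $R$, so no non-zero element of $R/zR$ is killed by both of them. We conclude that $D_c=zD_c$, that is, $M_c$ has no $z$-torsion.
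\end{proof}

To exclude the case $D(A)^F=0$, we create one Frobenius invariant class by a Kummer base change. The filtration by Tate twists used below replaces the roots of unity that may be missing in $k$. Compare with the study of the curves $y^\ell=f(x)$ by Li, Love, Stubley~\cite{LLS}.

\begin{lemma}\label{lem:kummer}
Assume that $0$ splits in $Y$ as well, and let $\kappa\colon X\to X$ be the map $t\mapsto t^\ell$. Let $A$ be a simple $\FF_\ell[H]$-module, which is non-trivial if $d=1$. Then $H^1(\overline X,\kappa^*\cA)^F\ne 0$.
\end{lemma}
\begin{proof}
For a constructible sheaf $\cF$ of $\FF_\ell$-vector spaces on $X$, let $m_i(\cF)$ be the algebraic multiplicity of $1$ as an eigenvalue of $F$ on $H^i(\overline X,\cF)$. The number
$$
\chi(\cF)=m_0(\cF)-m_1(\cF)+m_2(\cF)
$$
is additive in short exact sequences. We need to show that $m_1(\kappa^*\cA)>0$.

The sheaf $\kappa_*\FF_\ell/\FF_\ell$ has zero stalks at $0$ and $\infty$. Outside these points, $\kappa$ is a $\mu_\ell$-torsor, so its geometric fibers are affine lines over $\FF_\ell$. Filter the functions on the fibers by degree. This gives a filtration on $\kappa_*\FF_\ell/\FF_\ell$ whose graded pieces are the extensions by zero of the sheaves $\FF_\ell(-i)$, where $1\leqslant i\leqslant \ell-1$. Let $\nu$ be the number of such $i$ with $q^i\equiv 1\pmod\ell$. We have $\nu\geqslant 1$. Using the description of the stalks of $\cA$ at $0$ and $\infty$, we obtain
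$$
\chi(\kappa^*\cA)=\chi(\cA\otimes\kappa_*\FF_\ell)=\sum_{i=0}^{\ell-1}\chi\big(\cA(-i)\big)-2\nu d\cdot\dim A\,.
$$

If $A$ is non-trivial, then $\chi\big(\cA(-i)\big)\leqslant 0$ by~\eqref{eq:H02}. Hence $\chi(\kappa^*\cA)<0$ and $m_1(\kappa^*\cA)>0$.

If $A$ is trivial, then by~\eqref{eq:H02}, the terms $m_0$ contribute at most $\nu+1$ to the sum, and so do the terms $m_2$. Since $d\geqslant 2$, we get $\chi(\kappa^*\cA)\leqslant 2\nu+2-4\nu\leqslant 0$. As $m_0(\kappa^*\cA)\geqslant 1$, we again have $m_1(\kappa^*\cA)>0$.
\end{proof}

\begin{theo}\label{theo:l}
If $\ell\ne p$ and assumption~\eqref{eq:star} holds, then $Q$ is realizable over $Y$.
\end{theo}
\begin{proof}
By Lemma~\ref{lem:poles} and Lemma~\ref{lem:disjoint}, after a base change of large prime degree, the points $0$, $\infty$ and all points of $\kappa(\Sigma)$ split in $Y$. Then $\kappa$ and $g$ have no common branch point. So $Y_\kappa$ is connected, and the sheaf associated with $Y_\kappa$ and $A$ is $\kappa^*\cA$. Replace $Y$ by $Y_\kappa$.

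Now $g$ is \'etale over $\Sigma$, and by Lemma~\ref{lem:kummer}, we have $H^1(\overline X,\cA)^F\ne 0$ for all simple quotients $A$ of $Q$. By Remark~\ref{rmk:inj} and Proposition~\ref{prop:lattes}, the Latt\`es tower satisfies both conditions of Proposition~\ref{prop:criterion}.
\end{proof}

\section{The case of a prime equal to the characteristic}\label{sec:p}

In this section $\ell=p$. For $n\geqslant 1$, put
$$
h_n(t)=t^{q^{n!}}-t\,,
$$
and let $X_{n+1}\to X_n$ be given by the additive polynomial $\sum_{i=0}^{n}t^{q^{i\cdot n!}}$. These maps are \'etale over $\Ab^1$ and totally ramified over $\infty$. Since $g$ is \'etale over $\infty$, they form a tower, which we call the additive tower.

\begin{lemma}\label{lem:filtr}
The sheaf $\cC|_{\Ab^1}$ has an exhaustive increasing filtration whose graded pieces $\gr_j$, $j\geqslant 0$, are pull-backs of $\Gal(\bar k/k)$-modules with the following properties:
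\begin{itemize}
\item[(i)]
we have $\gr_0=\FF_p$, and for $j\geqslant 1$, the module $\gr_j$ is a quotient of the $j$-th tensor power of $\bar k$ over $\FF_p$;
\item[(ii)]
for any $m\geqslant 1$, the module $\gr_2$ contains a direct sum of $m-1$ copies of the regular representation of $\Gal(\FF_{q^{2m}}/k)$.
\end{itemize}
\end{lemma}
\begin{proof}
The geometric generic fiber of $h_n$ is a torsor under the additive group of ${k_n=\FF_{q^{n!}}}$. A compatible choice of base points identifies the inverse limit of the fibers with the limit $P$ of the groups $k_n$ with respect to the trace maps. The absolute Galois group of $k(X)$ acts on $P$ by transformations of the form $y\mapsto\sigma(y)+b(\sigma)$, and the generic stalk of $\cC$ is the algebra of locally constant functions $P\to\FF_p$.

This algebra is generated by the additive functions. The trace pairings $k_n\times k_n\to\FF_p$ identify the space of additive functions with the Galois module $\bar k$. Let the $j$-th term of the filtration be the span of products of at most $j$ additive functions. Translations preserve the filtration and act trivially on the graded pieces, which gives~(i).

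Let $\theta_i=F^i\theta$, where $i\in\Z/2m$, be a normal basis of $\FF_{q^{2m}}$ over $k$. The $\theta_i$ are linearly independent additive functions, so their products over unordered pairs of distinct indices are linearly independent in $\gr_2$. For each $a$ with $0<a<m$, the products $\theta_i\theta_{i+a}$ span a regular representation, and different $a$ involve different pairs. This gives~(ii).
\end{proof}

\begin{prop}\label{prop:additive}
Let $A$ be a simple $\FF_p[H]$-module. Then for the additive tower, the group $D(A)_F$ is finite. If $A$ is non-trivial or $d\geqslant 2$, then the group $D(A)^F$ is infinite.
\end{prop}
\begin{proof}
Put $U=\Ab^1_{\bar k}$, $W=H^1_c(U,\cA)$, and $D_c=H^1_c(U,\cA\otimes\cC)$. The group $W$ is finite. The stalk of $\cC$ at $\infty$ is $\FF_p$, so we have exact sequences
$$
\cA_\infty\longrightarrow D_c\longrightarrow D(A)\longrightarrow 0\,,\qquad 0\longrightarrow A^H\longrightarrow\cA_\infty\longrightarrow W\,.
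$$
By the first one, it is enough to prove both assertions for $D_c$. By the second one, $W\ne 0$ when $A$ is non-trivial or $d\geqslant 2$, because $\dim\cA_\infty=d\cdot\dim A$.

Let $\cF$ be a direct limit of locally constant sheaves of $\FF_p$-vector spaces on $U$. The group $H^0_c(U,\cA\otimes\cF)$ vanishes, because the preimage of $U$ in $\overline C$ is a connected affine curve and $\cA_C$ is locally constant. The group $H^2_c(U,\cA\otimes\cF)$ vanishes, being the second cohomology of a $p$-torsion sheaf on $\overline X$. Hence the functor $\cF\mapsto H^1_c(U,\cA\otimes\cF)$ is exact. By Lemma~\ref{lem:filtr}, the Galois module $D_c$ has an exhaustive filtration with graded pieces $W\otimes\gr_j$.

For $j\geqslant 1$, the module $W\otimes\gr_j$ is a quotient of $\big(W\otimes\bar k^{\otimes(j-1)}\big)\otimes\bar k$. The latter is a $\bar k$-vector space with a discrete semilinear Galois action. By Galois descent, it is a direct sum of copies of $\bar k$, so $F-1$ is surjective on it. Thus $(W\otimes\gr_j)_F=0$ for all $j\geqslant 1$. It follows that the map $W_F\to(D_c)_F$ is surjective, and $(D_c)_F$ is finite.

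Now let $m$ be such that $F^{2m}$ acts trivially on $W$, and let $V\subset\gr_2$ be the submodule from Lemma~\ref{lem:filtr}(ii). Since $D_c$ is a discrete Galois module, it has a finite submodule $V'$ that maps onto $W\otimes V$. Then
$$
\dim D_c^F\geqslant\dim\,(V')^F=\dim V'_F\geqslant\dim\,(W\otimes V)_F=(m-1)\dim W\,.
$$
The number $m$ can be arbitrarily large, so $D_c^F$ is infinite when $W\ne 0$.
\end{proof}

Proposition~\ref{prop:criterion} and Proposition~\ref{prop:additive} together yield the following result.

\begin{theo}\label{theo:p}
If $\ell=p$ and assumption~\eqref{eq:star} holds, then $Q$ is realizable over $Y$.
\end{theo}

\section{Solvable groups}

We pass from $\ell$-groups to solvable groups by the Frattini argument, as in the proof of Shafarevich's theorem in~\cite{SW}. Some additional care is needed to keep assumption~\eqref{eq:star}.

\begin{theo}\label{theo:main}
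Let $C\to X$ be a connected cover in which $\infty$ splits, and let ${\Gamma\subset\Aut(C/X)}$ be a subgroup. Let $G$ be a finite solvable group of order prime to $|\Gamma|$ with an action of $\Gamma$. If $C/\Gamma=X$, assume in addition that $G\rtimes\Gamma$ is generated by the conjugates of $\Gamma$.

Then there are a cover $h\colon X\to X$ with $h(\infty)=\infty$ and a connected Galois cover $Y\to(C/\Gamma)_h$ with group $G\rtimes\Gamma$ such that $Y/G=C_h$ as $\Gamma$-covers, the morphism $Y\to C_h$ is \'etale, and $\infty$ splits in $Y$.
\end{theo}
\begin{proof}
We use induction on $|G|$, the case of the trivial group being clear. Let $G$ be non-trivial. Put $\widehat G=G\rtimes\Gamma$ and let $\Phi$ be the intersection of $G$ with the Frattini subgroup of $\widehat G$. We have $\Phi\ne G$, because $G\cdot\Gamma=\widehat G$ and $\Gamma\ne\widehat G$. Let $N/\Phi$ be a minimal normal subgroup of $\widehat G/\Phi$ contained in $G/\Phi$. It is an $\ell$-group for a prime $\ell$ dividing $|G|$. Let $Q_0$ be a Sylow $\ell$-subgroup of $N$, so that $N=\Phi Q_0$. By the Frattini argument, $\widehat G$ is generated by $\Phi$ and the normalizer of $Q_0$. Hence $Q_0$ is normal in $\widehat G$.

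Choose a minimal subgroup $H\subset\widehat G$ with $Q_0H=\widehat G$. It is proper, because $Q_0$ does not lie in the Frattini subgroup. The group $H$ maps onto $\Gamma$. By the Schur--Zassenhaus theorem, after a conjugation we have $H=H_0\rtimes\Gamma$, where $H_0=H\cap G\ne G$. Next choose a subgroup $Q\subset Q_0$ that is minimal among the normal subgroups of $\widehat G$ with $QH=\widehat G$.

Suppose that $C/\Gamma=X$. The normal closure of $\Gamma$ in $H$ maps onto $\widehat G/Q_0$, so it equals $H$ by minimality. Further, suppose that $Q$ has a simple quotient $Q/Q'$ with trivial action of $H$. Then $Q'$ is normal in $\widehat G$ and $Q/Q'$ is central in $\widehat G/Q'$. Hence $Q'H$ is a normal subgroup of $\widehat G$ that contains $\Gamma$. So $Q'H=\widehat G$, which contradicts the choice of $Q$.

Thus in all cases the induction hypothesis applies to $H_0$. It gives a curve $Y'$ with an action of $H$ such that $Y'$, $H$, $H_0$, $\ell$, $Q$ are as in Section~\ref{sec:towers} and satisfy assumption~\eqref{eq:star}. By Theorem~\ref{theo:l} or Theorem~\ref{theo:p}, the group $Q$ is realizable over $Y'$. Let $Z$ be the resulting cover with group $Q\rtimes H$. The subgroup $Q\rtimes H_0$ acts freely on $\overline Z$. It is the preimage of $G$ under the surjective homomorphism $Q\rtimes H\to\widehat G$ given by multiplication. The quotient of $Z$ by the kernel of this homomorphism is the required curve $Y$.
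\end{proof}

\begin{remark}\label{rmk:adm}
When $C/\Gamma=X$, the assumptions on the solvable group $G$ mean that it is an admissible $\Gamma$-group in the sense of~\cite{LWZ}. So, as soon as $\FF_q(t)$ has one $\Gamma$-extension split completely at $\infty$, every solvable admissible $\Gamma$-group occurs equivariantly as the Galois group of an unramified extension, split completely over $\infty$, of some $\Gamma$-extension of $\FF_q(t)$.
\end{remark}

\begin{cor}\label{cor:main}
Let $K$ be a global function field, let $S$ be a finite set of places of $K$, let $G$ be a finite solvable group, and let $d\geqslant 2$. Then infinitely many separable extensions $K\subset L$ of degree $d$ admit an everywhere unramified Galois extension $L\subset M$ with group $G$ such that $M$ has the same constant field as $K$ and all places in $S$ split completely in $M$.
\end{cor}
\begin{proof}
Let $k$ be the constant field of $K$ and let $X'$ be the curve over $k$ with function field $K$. By weak approximation, there is a monic polynomial of degree $d$ over $k(t)$ that is Eisenstein at $0$ and is arbitrarily close at $\infty$ to $\prod_{i=1}^d(y-t^i)$. It defines a connected cover $C\to X$ of degree $d$ in which $\infty$ splits. Theorem~\ref{theo:main} with trivial $\Gamma$ gives a connected \'etale $G$-cover $Y\to C_h$ such that $\infty$ splits in $Y$.

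By Lemma~\ref{lem:poles}, there is a cover $f\colon X'\to X$ that sends $S$ to $\infty$ and whose degree is prime to that of $Y$. The curve $Y_f$ is geometrically connected by Lemma~\ref{lem:disjoint}. The fields $M=k(Y_f)$ and $L=M^G$ have all the stated properties.

Finally, given finitely many such fields $L$, choose for each of them a place of $K$ that does not split completely in it. Adding these places to $S$, we obtain a new field.
\end{proof}

\begin{cor}\label{cor:class}
Let $K$ be a global function field and let $d\geqslant 2$. Any finite abelian group embeds into the group of degree zero divisor classes of infinitely many separable geometric extensions of $K$ of degree $d$.
\end{cor}
\begin{proof}
Apply Corollary~\ref{cor:main} to the given group $G$. Since $L\subset M$ is unramified, abelian and geometric, the Artin map sends the group of degree zero divisor classes of $L$ onto $G$. A quotient of a finite abelian group is isomorphic to a subgroup of it.
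\end{proof}

\begin{thebibliography}{99}

\bibitem{SGA4}
M.\,Artin, A.\,Grothendieck, J.-L.\,Verdier, {\it Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}, Lecture Notes in Math., {\bf 305}, Springer, 1973.

\bibitem{Ces}
K.\,\v{C}esnavi\v{c}ius, {\it Selmer groups and class groups}, Compos. Math., {\bf 151} (2015), 416--434.

\bibitem{Ell}
J.\,S.\,Ellenberg, {\it Selmer groups and Mordell--Weil groups of elliptic curves over towers of function fields}, Compos. Math., {\bf 142} (2006), 1215--1230.

\bibitem{EVW}
J.\,S.\,Ellenberg, A.\,Venkatesh, C.\,Westerland, {\it Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math., {\bf 183} (2016), 729--786.

\bibitem{KNS}
J.\,K\"onig, D.\,Neftin, J.\,Sonn, {\it Unramified extensions over low degree number fields}, arXiv:1901.03985.

\bibitem{LL}
A.\,Landesman, I.\,Levy, {\it Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

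\bibitem{LLS}
W.\,Li, J.\,Love, E.\,Stubley, {\it On $\ell$-torsion in degree $\ell$ superelliptic Jacobians over $\FF_q$}, arXiv:2412.20719.

\bibitem{LWZ}
Y.\,Liu, M.\,M.\,Wood, D.\,Zureick-Brown, {\it A predicted distribution for Galois groups of maximal unramified extensions}, Invent. Math., {\bf 237} (2024), 49--116.

\bibitem{SW}
A.\,Schmidt, K.\,Wingberg, {\it \v{S}afarevi\v{c}'s theorem on solvable groups as Galois groups}, arXiv:math/9809211.

\bibitem{ST}
I.\,Setayesh, J.\,Tsimerman, {\it High $\ell$-torsion rank for class groups over function fields}, arXiv:2006.07987.

\bibitem{Sha}
I.\,R.\,Shafarevich, {\it Construction of fields of algebraic numbers with given solvable Galois group}, Izv. Akad. Nauk SSSR Ser. Mat., {\bf 18} (1954), 525--578.

\bibitem{Wat}
W.\,C.\,Waterhouse, {\it Abelian varieties over finite fields}, Ann. Sci. \'Ecole Norm. Sup. (4), {\bf 2} (1969), 521--560.

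\bibitem{Wood}
M.\,M.\,Wood, {\it Nonabelian Cohen--Lenstra moments}, with an appendix by the author and P.\,M.\,Wood, Duke Math. J., {\bf 168} (2019), 377--427.

\end{thebibliography}

\end{document}
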